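\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\bbR{{\mathbb R}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\DeclareMathOperator{\conv}{conv}

\begin{document}


\title{Mean value estimates on convex curves in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that any $N$ points on any convex curve in $\bbR^d$ satisfy the bounds of Vinogradov's mean value theorem, with constants which depend on neither the curve nor the spacing of the points.
\end{abstract}

\maketitle

\section{Introduction}

Let $\gamma:I\to\bbR^d$ be a continuous curve which is {\it convex}, meaning that no affine hyperplane contains $\gamma(t)$ for more than $d$ values of $t$. Examples are the simple curves $(t,t^2,\dots,t^{d-1},\phi(t))$ with $\phi^{(d)}>0$, however flat $\phi$ may be. For a finite set $P$ of points on $\gamma$, let $J_s(P)$ be the number of solutions of
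$$
\xi_1+\dots+\xi_s=\xi_{s+1}+\dots+\xi_{2s},\qquad \xi_i\in P .
$$
We seek bounds for $J_s(P)$ in terms of $N=\#P$ alone. Our point of departure is a theorem of Cushman, Demeter and Wu \cite{CDW}.

\begin{theorem}\label{cdw}
If $P$ lies on the graph of a strictly convex function in $\bbR^2$, then $J_3(P)\le C(\epsilon)N^{3+\epsilon}$ for every $\epsilon>0$.
\end{theorem}

\noindent This result leaves two problems open:

\noindent(i) to find the corresponding bound for convex curves when $d>2$, and

\noindent(ii) to find a decoupling inequality which explains such bounds.

\noindent We settle both. Throughout, $p=d(d+1)$.

\begin{theorem}\label{mean}
Let $P$ consist of $N$ points on a convex curve in $\bbR^d$. For $\epsilon>0$ and complex numbers $a_\xi$,
$$
\lim_{X\to\infty}\Big(\frac1{(2X)^d}\int_{[-X,X]^d}\Big|\sum_{\xi\in P}a_\xi e^{2\pi ix\cdot\xi}\Big|^p dx\Big)^{1/p}
\le C(d,\epsilon)N^\epsilon\Big(\sum_{\xi\in P}|a_\xi|^2\Big)^{1/2}.
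$$
Consequently, for every $s\ge1$,
$$
J_s(P)\le C(d,\epsilon)\,N^{\epsilon}\big(N^s+N^{2s-d(d+1)/2}\big).
$$
\end{theorem}

Call a $C^d$ curve {\it admissible} if the determinants
$\det\big(\gamma_i^{(j)}\big)_{1\le i,j\le m}$, $1\le m\le d$, never vanish. An {\it arc} is a compact parameter interval of positive length, and arcs are called disjoint if their interiors are. The {\it spectrum} of a function is the support of its Fourier transform.

\begin{theorem}\label{dec}
Let $\gamma$ be admissible and let $\theta_1,\dots,\theta_N$ be any disjoint arcs. If $f_j\in L^2(\bbR^d)$ has spectrum in the convex hull of $\gamma(\theta_j)$, then
$$
\Big\|\sum_{j}f_j\Big\|_p\le C(d,\epsilon)\,N^\epsilon\Big(\sum_j\|f_j\|_p^2\Big)^{1/2}.
$$
\end{theorem}

\begin{theorem}\label{seq}
Let $k\ge1$, and suppose that the differences of order $k+1$ of the real sequence $a_1,\dots,a_N$ are positive. If $s\ge(k+1)(k+2)/2$, the equation
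$$
a_{n_1}+\dots+a_{n_s}=a_{n_{s+1}}+\dots+a_{n_{2s}}
$$
has at most $C(s,\epsilon)N^{2s-k-1+\epsilon}$ solutions. In particular, there are at least $c(s,\epsilon)N^{k+1-\epsilon}$ distinct sums $a_{n_1}+\dots+a_{n_s}$.
\end{theorem}

\noindent Several remarks are in order.

\noindent(a) The points $(n,\dots,n^d)$, $1\le n\le N$, show that the exponents in Theorem \ref{mean} are sharp. For these points the theorem is due to Bourgain, Demeter and Guth \cite{BDG} and to Wooley \cite{W}. For general sets on the moment curve their arguments lose a small power of the ratio of diameter to spacing. The removal of that loss is Conjecture 1.2 of \cite{CDW}, which is thus the special case of Theorem \ref{mean} for one curve.

\noindent(b) Roy \cite{R} proved a decoupling inequality which is uniform over convex curves in the plane. Its loss is a small power of a geometric scale. Theorem \ref{dec} involves no scale and allows any partition, and this is what is needed for Theorem \ref{mean}.

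\noindent(c) The example $a_n=n^{k+1}$ shows that the powers of $N$ in Theorem \ref{seq} are sharp. The earlier results of this kind, \cite{HRR} for sumsets and \cite{BHR} for the number of solutions, use at least $2^k$ summands. The case $k=1$ follows from Theorem \ref{cdw}.

\noindent(d) The geometric idea has a parallel in Oberlin's work \cite{O} on convolution with measures on flat curves. There a Jacobian is bounded below without any lower bound for the torsion, by an induction on $d$ together with monotonicity. Lemma \ref{geom} gives a bound of a similar kind. It uses the piecewise monotonicity of $x\cdot\gamma'$, and has convex bodies where \cite{O} has weights. The lemma separates the pieces and makes them transversal, as a curvature hypothesis would ordinarily do.

\noindent(e) We borrow the broad--narrow argument of \cite{BG}, the bilinear orthogonality step of efficient congruencing \cite{W}, \cite{GLYZ}, the sector estimate of \cite{CDW}, and the iteration for cones of \cite{PS}. The last step uses the high--low method and pruning of \cite{GMW}. For the use of a cone to estimate the high part when $d=3$, see \cite{GM}. The main new point is that a near-extremal configuration is forced to have a common geometric scale (Lemmas \ref{profile} and \ref{two}). Since we argue by contradiction, we obtain no explicit replacement for $N^\epsilon$.

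Theorems \ref{mean}--\ref{seq} are proved in \S2, assuming lemmas whose proofs are given in \S3.

\section{Proofs of Theorems}

\noindent{\bf Proof of Theorem \ref{dec}.}
\begin{proof}
For an arc $\theta=[t,t']$ let $\cC(\theta)$ be the closed convex cone generated by $\gamma'(\theta)$, and put
$$
S(\theta)=\big(\gamma(t)+\cC(\theta)\big)\cap\big(\gamma(t')-\cC(\theta)\big).
$$
This set contains $\conv\gamma(\theta)$. We prove the theorem for spectra in $S(\theta_j)$, by induction on $d$. For $d=1$ it is Plancherel's theorem, so let $d\ge2$.

After a change of sign and of parameter, $\gamma_1(t)=t$. Then $\gamma'=(1,\Gamma)$, where $\Gamma$ is admissible in $\bbR^{d-1}$. A {\it body} is a compact convex set $E=-E$ with interior, and $h_E(x)=\max_{\xi\in E}x\cdot\xi$. We write $|\cdot|$ for Lebesgue measure. Define the body $Q(\theta)=\conv(\pm\gamma'(\theta))$. If $\theta,\theta'\subset\tau$ and $\theta$ lies to the left of $\theta'$, the definitions give
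\begin{equation}\label{basic}
S(\theta)\subset\gamma(t)+|\theta|\,Q(\theta),\qquad S(\theta)\subset S(\tau),\qquad S(\theta')-S(\theta)\subset\cC(\tau).
\end{equation}
Say that $\theta$ {\it absorbs} the body $E$ if $\gamma(t')-\gamma(t)+E\subset\cC(\theta)$. For example, $\theta$ absorbs $S(\theta)-S(\theta)$. If $\tau$ contains $\theta$ and, on each side of $\theta$, an arc which absorbs $E$, then
\begin{equation}\label{buffer}
S(\theta)+E\subset S(\tau).
\end{equation}

\begin{lemma}\label{geom}
For $x\ne0$ the function $x\cdot\gamma'$ has at most $d-1$ zeros. Moreover, let $E$ be a body.

\noindent{\rm(a)} If $t_1<\dots<t_d$ and each $Q([t_m,t_{m+1}])$ contains $E$, then
$\max_m|x\cdot\gamma'(t_m)|\ge h_E(x)$ for all $x$. Thus
$$|\det(\gamma'(t_1),\dots,\gamma'(t_d))|\ge 2^{-d}d!\,|E|.$$

\noindent{\rm(b)} If $J_1,\dots,J_{6d}$ are disjoint arcs and each $Q(J_m)$ contains $E$, then for every $x$ there is an $m$ with $|x\cdot\gamma'|\ge h_E(x)$ throughout $J_m$.

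\noindent{\rm(c)} If in addition each $|J_m|\ge r$, any arc containing all the $J_m$ absorbs $rE$.
\end{lemma}

\noindent To verify the hypotheses we will use the fact that, for bodies $E'\subset E$,
\begin{equation}\label{vol}
E'\supset c(d)\,\frac{|E'|}{|E|}\,E .
\end{equation}
(By John's theorem $E$ may be taken comparable to the unit ball. Then $|E'|$ is at most a constant times the least width of $E'$.)

\medskip
\noindent{\it Step 1: near-extremal configurations.}
Let $\cD(N)$ be the best constant in
\begin{equation}\label{lp}
\Big\|\sum f_j\Big\|_p\le\cD(N)\Big(\sum\|f_j\|_p^p\Big)^{1/p},
\end{equation}
over all admissible curves, all collections of at most $N$ disjoint arcs, and all $f_j\in L^2$ with spectrum in $S(\theta_j)$. By \eqref{basic}, $\cD$ is submultiplicative. So $\cD(N)=N^{\beta+o(1)}$, where $\beta=\frac12-\frac1p+\eta$ and $\eta\le\frac12$. Sorting the $f_j$ by the dyadic size of their norms gives
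\begin{equation}\label{l2}
\Big\|\sum f_j\Big\|_p\le N^{\max(\eta,0)+o(1)}\Big(\sum\|f_j\|_p^2\Big)^{1/2}.
\end{equation}
We assume $\eta>0$ and seek a contradiction. Put $L=p/\eta$.

Let $N=2^k\to\infty$, passing to subsequences when convenient. For each $N$ choose a curve and arcs $\theta_j$, numbered from left to right, for which the best constant in \eqref{lp} is at least $\cD(N)/2$. For $0\le s\le1$, divide the indices into consecutive {\it blocks of depth} $s$, of size $2^{\lfloor(1-s)k\rfloor}$. There are at most $2N^s$ of them. We identify a block with the smallest arc containing its arcs, and write $\theta_j(s)$ for the block of depth $s$ which contains $j$.

For a set $G$ of indices, depending on $N$, put $f_G=\sum_{j\in G}f_j$. Call $G$ {\it essential} if the best constant in \eqref{lp} for sums over $G$ is $N^{\beta-o(1)}$. If an essential set is divided into $N^{o(1)}$ parts, one part is essential. An essential set remains so when $O(N^{1-\epsilon})$ indices are removed, $\epsilon>0$ being fixed. Also, given $u<1$, there is a block $\tau$ of depth $u$ such that $G\cap\tau$ is essential with $N$ replaced by the size of $\tau$. This follows by applying \eqref{lp} to the blocks of depth $u$. We call the passage to such a $\tau$ {\it zooming at} $u$. The new depth $s$ corresponds to the old depth $u+(1-u)s+o(1)$.

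When an essential $G$ is given, we choose $(f_j)_{j\in G}$ with $\sum\|f_j\|_p^p=1$ and $\|f\|_p=N^{\beta-o(1)}$, where $f=f_G$. For $H\subset G$, summing over the blocks of depth $s$, we have
\begin{equation}\label{blocks}
\sum_\theta\|f_{H\cap\theta}\|_p^p\le N^{p\beta(1-s)+o(1)},\qquad
\sum_\theta\|f_{H\cap\theta}\|_p^2\le N^{2\beta-2\eta s+o(1)}.
\end{equation}
Say that $H$ is {\it large on} $\Omega\subset\bbR^d$ if
$$
\int_\Omega|f|^p\ge N^{p\beta-o(1)}\quad\text{and}\quad|f_H|\ge N^{-o(1)}|f|\ \text{on }\Omega .
$$
Such an $H$ is essential.

\begin{lemma}\label{broad}
Fix $M$ and suppose that $H$ is large on $\Omega$. There are distinct blocks $I_1,\dots,I_M$, of a common depth $o(1)$, such that the sets $H\cap I_m$ are all large on one subset of $\Omega$. Similarly, given any linear ordering of $H$, there are $M$ disjoint intervals in that ordering which are all large on one subset of $\Omega$.
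\end{lemma}

\medskip
\noindent{\it Step 2: a common scale.}
So far nothing is known about the sizes of the blocks. The next lemma finds a unit $R$ in which to measure their logarithms. This unit may be far larger than $\log N$.

\begin{lemma}\label{profile}
There are an essential set $G$, positive numbers $\ell_0,v_0,R$ depending on $N$, with $R\to\infty$, and nondecreasing functions $\ell:(0,1)\to[-\infty,\infty]$ and $v:(0,1)\to[0,\infty]$ with the following properties. Call $s$ {\rm regular} if $\ell$ and $v$ are continuous at $s$. For regular $s$, uniformly in $j\in G$,
$$
\frac1R\log\frac{\ell_0}{|\theta_j(s)|}\to\ell(s),\qquad
\frac1R\log\frac{v_0}{|Q(\theta_j(s))|}\to v(s).
$$
With $s_*=1/(4L^2)$ we have $v(s_*)<\infty$ and
$$\ell(s_*/L^2)\le0\le\ell(s_*)\le1\le\ell(1/4).$$
\end{lemma}

\begin{lemma}\label{two}
Let $u<s<t<1/2$ be regular, with $v(u)<\infty$.

\noindent{\rm(a)} If $t-u>L(s-u)$ and $\ell(s)>-\infty$, then
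$\ell(t)\ge\ell(s)+\big(v(s)-v(u)\big)/d$.

\noindent{\rm(b)} If $t-s<(s-u)/L$ and $v(s)<\infty$, then
$\ell(t)\le\ell(s)+v(s)-v(u)$.
\end{lemma}

All but countably many depths are regular. We claim that $\ell$ and $v$ are finite on $(0,1/2)$. If $\ell=-\infty$ somewhere, let $b\le s_*$ be the supremum of such depths. Then (b), with $s<b<t$ and $s,t$ close to $b$, is a contradiction. Next suppose that the supremum $b\ge s_*$ of the depths where both functions are finite is less than $1/2$. By (b), $\ell(t)<\infty$ for some regular $t>b$. Then (a), with $u<b<s$ and $u,s$ close to $b$, gives $v(s)<\infty$, again a contradiction.

We also claim that $\ell$ is strictly increasing on $(1/4,1/2)$. Otherwise extend an interval of constancy as far as possible to the left, obtaining $(b,b')$. Here $b>0$, since $\ell(s_*/L^2)<\ell(1/4)$. By (a), with $u<b<s<t<b'$, the function $v$ is constant near $b$. By (b), so is $\ell$, contrary to the choice of $b$.

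Now zoom at a regular depth in $(1/4,1/3)$ and reparametrize $\ell$ and $v$ accordingly. They become finite on $[0,1/6]$ and continuous at $0$, with $\ell$ strictly increasing, and Lemma \ref{two}(a) remains true. Let $\tau$ be the block of depth $0$. Give $\bbR^d$ a Euclidean structure in which $Q(\tau)$ is comparable to the unit ball.

\medskip
\noindent{\it Step 3: transversality and separation.}
Apply Lemma \ref{broad} with $M=2d-1$ and keep every other block. This gives blocks $I_1,\dots,I_d$ with
$$\int\min_m|f_{G\cap I_m}|^p\ge N^{p\beta-o(1)}.$$
By \eqref{vol} and the continuity of $v$ at $0$, the body $Q$ of each omitted block contains a ball of radius $e^{-o(R)}$. If $y_m\in\conv\gamma'(I_m)$ and $x$ is given, then $x\cdot y_m$ is a value of $x\cdot\gamma'$ on $I_m$. So Lemma \ref{geom}(a) shows that the least singular value of the matrix $(y_1,\dots,y_d)$ is at least $e^{-o(R)}$. Hence
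\begin{equation}\label{trans}
\Big|\sum_m\big(\gamma(t_m)-\gamma(t_m')\big)\Big|\ge e^{-o(R)}\max_m|t_m-t_m'|,\qquad t_m,t_m'\in I_m .
\end{equation}

Fix a small $a>0$ and regular depths $s_0<\dots<s_n$ with
$$
\frac\eta{40}<s_0<\frac\eta{20},\qquad\frac1{10}<s_n<\frac18,\qquad\frac a2\le s_{i+1}-s_i\le a .
$$
The constants in $O(a)$ will depend only on $d$ and $\eta$. Those implied by $\lesssim$ may depend on these depths, but not on $N$. Let $r_i$ be the least power of $2$ with $r_i\ge|\theta_j(s_i)|$ for all $j\in G$.

For each $i$ choose regular depths $s_i-a^2<u<b_0<\dots<b_d<s_i$ with $b_{m+1}-u>L(b_m-u)$. Using Lemma \ref{two}(a) $d$ times, we get
$$
\ell(s_i)>\ell(b_d)\ge\ell(b_0)+v(b_0)-v(u).
$$
Let $\theta^+$ be a block of depth $u$. By \eqref{vol} and Lemma \ref{geom}(c), an arc containing $6d$ blocks of depth $b_0$ which meet $G\cap\theta^+$ absorbs $e^{\kappa R}r_iQ(\theta^+)$. Here $\kappa>0$ is independent of $N$ and $i$. In each $\theta^+$ discard the first $6d$ and the last $6d$ such blocks. This removes $O(N^{1-b_0+u})$ indices, whose contribution is negligible in $L^p$.

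Classify the remaining $j$ by the position of $\theta_j(s_i)$ within the corresponding $\theta^+$, for all $i$. There are $N^{O(a)}$ classes. Keeping a suitable class in each $I_m$, we obtain $G'\subset G$ with
\begin{equation}\label{Phi}
\int\Phi^p\ge N^{p\beta-O(a)},\qquad\Phi=\min_m|f_{G'\cap I_m}| .
\end{equation}
The blocks of depth $s_i$ which meet $G'$ are the {\it arcs of level} $i$. The {\it children} of such an arc are the arcs of level $i+1$ inside it. Distinct arcs $\theta$ of level $i$ lie in distinct blocks $\theta^+$, and $\theta^+$ lies in the parent of $\theta$. By \eqref{buffer},
\begin{equation}\label{sep}
S(\theta)+e^{\kappa R}r_iQ(\theta)\subset S(\theta^+).
\end{equation}
Taking first coordinates, we see that the arcs of level $i$ are at least $2e^{\kappa R}r_i$ apart.

\medskip
\noindent{\it Step 4: a level set.}
The following form of pruning is standard.

\begin{lemma}\label{prune}
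Let $E$ be a body, $A>d$, and $w=|E|(1+h_E)^{-A}$. Suppose $F\in L^2$ has spectrum in a translate of $2E$. Then $|F|^2\lesssim|F|^2*w$. There are functions $\chi_\lambda\ge0$, $\lambda\in2^{\mathbb Z}$, with sum $1$, such that every subsum has spectrum in $E$ and, for all $\Lambda>0$,
$$
|F|\sum_{\lambda\le\Lambda}\chi_\lambda\lesssim\Lambda,\qquad
|F|\sum_{\lambda>\Lambda}\chi_\lambda\lesssim\Lambda^{-1}\,|F|^2*w .
$$
The constants depend only on $d$ and $A$.
\end{lemma}

For $\theta$ of level $i$ we use $E=r_iQ(\theta)$ and $A=2d(n-i+1)$, and call the weight $w_\theta$. Then $\|w_\theta\|_1\lesssim1$. The inequality $w(x-y)\le w(x)(1+h_E(y))^A$ gives
\begin{equation}\label{weights}
w_\theta(x-y)\lesssim w_\theta(x)(1+r_i|y|)^{A},\qquad w_\theta*w_{\theta'}\lesssim w_{\theta'}
\end{equation}
for each child $\theta'$ of $\theta$.

For $\theta$ of level $n$ write $f_\theta=f_{G'\cap\theta}$, and let $g=\sum|f_\theta|^2*w_\theta$. By \eqref{blocks}, $\int g^{p/2}\le N^{p\beta-p\eta s_n+o(1)}$. For $\alpha\in2^{\mathbb Z}$ put
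$$
\Omega_\alpha=\{\alpha\le\Phi<2\alpha,\ g\le\alpha^2\},\qquad
f_\theta^\alpha=f_\theta\sum_{\alpha/N<\lambda\le N\alpha}\chi_\lambda ,
$$
with the $\chi_\lambda$ belonging to $f_\theta$. If $a$ is small, \eqref{Phi} gives $\sum\alpha^p|\Omega_\alpha|\ge N^{p\beta-O(a)}$. On $\Omega_\alpha$ we have $\sum_\theta|f_\theta-f_\theta^\alpha|=o(\alpha)$. Also $\sum_\alpha|f^\alpha_\theta|^p\lesssim(\log N)^p|f_\theta|^p$. So, by \eqref{blocks}, there is an $\alpha$ for which $\Omega=\Omega_\alpha$ has positive measure and the functions $F_\theta=2f_\theta^\alpha/\alpha$ satisfy
\begin{equation}\label{start}
\min_m\Big|\sum_{\theta\subset I_m}F_\theta\Big|\ge1\ \text{on }\Omega,\qquad
\sum_\theta\|F_\theta\|_p^p\le N^{-p\beta s_n+O(a)}|\Omega| .
\end{equation}
With $g_n=\sum|F_\theta|^2*w_\theta$ it follows that
\begin{equation}\label{gn}
\int g_n^{p/2}\le N^{-p\eta s_n+O(a)}|\Omega| .
\end{equation}

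An {\it $i$-cube} is a dyadic cube of side $1/r_i$. For a set $Y$, let $Y_i$ be the union of the $i$-cubes which meet $Y$. By the Cauchy--Schwarz inequality and \eqref{weights}, $g_n\gtrsim N^{-1}$ on $\Omega_n$. So $|\Omega_n|\le N^p|\Omega|$. Discard the points of $\Omega$ lying in an $i$-cube, for some $i$, in which $\Omega$ has density less than $N^{-p-1}$. Sort the other points by the dyadic sizes of these $n+1$ densities. We obtain $\Omega^*\subset\Omega$, of measure $N^{-o(1)}|\Omega|$, such that for each $i$ the $i$-cubes meeting $\Omega^*$ contain comparable amounts of $\Omega$. Therefore
\begin{equation}\label{unif}
|Y_i|\ge N^{-o(1)}|\Omega^*_i|\quad\text{if }Y\subset\Omega^*\text{ and }|Y|\gtrsim|\Omega^*| .
\end{equation}
Call $i<n$ {\it bad} if $|\Omega^*_{i+1}|>N^{20(p+1)a/\eta}|\Omega^*_i|$, and {\it good} otherwise. The numbers $|\Omega^*_i|$ increase with $i$, by a total factor of at most $N^{p+1}$. So at most $\eta/(20a)$ levels are bad.

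\medskip
\noindent{\it Step 5: descending through the levels.}
By \eqref{gn} there is $\sigma_n=N^{-2\eta s_n+O(a)}$ such that $g_n\le\sigma_n$ outside a set of measure $o(|\Omega^*|)$. With a large constant $B$, independent of $N$, put $\sigma_i=B\sigma_{i+1}$ for good $i$ and $\sigma_i=BN^a\sigma_{i+1}$ for bad $i$. If $a$ is small, then
\begin{equation}\label{sigma0}
\sigma_0\le N^{-\eta/10}.
\end{equation}
Starting from level $n$, define recursively, for $\theta$ of level $i$,
$$
\widetilde F_\theta=F_\theta\sum_{\lambda\le B\sigma_i}\chi_\lambda,\qquad
F_\theta=\sum_{\theta'\text{ a child of }\theta}\widetilde F_{\theta'}\quad(i<n),\qquad
g_i=\sum_\theta|F_\theta|^2*w_\theta ,
$$
where the $\chi_\lambda$ now belong to $F_\theta$. By \eqref{sep} and induction, $\widetilde F_\theta$ has spectrum in $S(\theta)+2r_iQ(\theta)\subset S(\theta^+)$, and for $i<n$ the function $F_\theta$ has spectrum in $S(\theta)$. So \eqref{lp} applies to the children of each arc. With \eqref{start} it gives, at level $i$,
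\begin{equation}\label{norms}
\sum_\theta\|F_\theta\|_p^p\le N^{-p\beta s_i+O(a)}|\Omega| .
\end{equation}
Expanding $|F_\theta|^2$ and using \eqref{weights}, we have
\begin{equation}\label{hl}
g_i\lesssim N^ag_{i+1},\qquad g_i\le Cg_{i+1}+|W|,\qquad
W=\sum_\theta\sum_{\theta'\ne\theta''}\big(\widetilde F_{\theta'}\overline{\widetilde F_{\theta''}}\big)*w_\theta .
\end{equation}
The inner sum is over children of $\theta$, and its terms have spectrum in $\pm\cC(\theta)$ by \eqref{basic}. None of these constants depends on $B$. If $B$ is large, Lemma \ref{prune} and \eqref{start} show that, summing at level $i$,
\begin{equation}\label{half}
\min_m\Big|\sum_{\theta\subset I_m}F_\theta(x)\Big|\ge\frac12
\quad\text{if }x\in\Omega\text{ and }g_{i'}(x)\le\sigma_{i'}\text{ for all }i'>i .
\end{equation}

If all the inequalities $g_i\le\sigma_i$ held at some point of $\Omega^*$, then \eqref{half} with $i=0$ would give $1\lesssim N^{s_0}\sigma_0$, contrary to \eqref{sigma0}. So there is an $i<n$ for which
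$$
Y=\{x\in\Omega^*:g_i(x)>\sigma_i\text{ and }g_{i'}(x)\le\sigma_{i'}\text{ for all }i'>i\}
$$
has measure $\gtrsim|\Omega^*|$. By the first inequality in \eqref{hl}, $i$ is good. Write $\sigma=\sigma_{i+1}$ and $K=N^{s_{i+1}}$. From \eqref{half} at level $i+1$ we get $\sigma K\gtrsim1$. We will estimate $|Y|/|Y_i|$ and then $|Y_i|$.

For an $i$-cube $Z$ let $\psi_Z$ be a Schwartz function adapted to $Z$, with $|\psi_Z|\ge1$ on $Z$ and spectrum in the ball of radius $r_i$. By \eqref{trans} and the separation of the arcs, the products $\psi_ZF_{\theta^1}\cdots F_{\theta^d}$, with $\theta^m\subset I_m$ of level $i$, have disjoint spectra. If $x\in Y\cap Z$, then \eqref{half} and \eqref{weights} give
$$
|Y\cap Z|\lesssim\int\Big(\sum_\theta|F_\theta|^2\Big)^d|\psi_Z|^2\lesssim g_i(x)^d|Z| .
$$
Hence
\begin{equation}\label{first}
|Y|\le N^{O(a)}\sigma^d\,|Y_i| .
\end{equation}

If $B$ is large, \eqref{weights} and \eqref{hl} show that $|W|\ge\sigma$ on all of $Y_i$. To estimate $W$ we need one more lemma, whose second part uses the induction hypothesis.

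\begin{lemma}\label{cone}
Let $\theta$ range over at most $K$ disjoint arcs in $\tau$, and let $W_\theta\in L^2$ have compact spectrum in $\pm\cC(\theta)$.

\noindent{\rm(a)} For $2\le r<\infty$,
$$\Big\|\sum W_\theta\Big\|_r\le C(r,\epsilon)K^{1-2/r+\epsilon}\Big(\sum\|W_\theta\|_r^r\Big)^{1/r}.$$

\noindent{\rm(b)} Let $d\ge3$, $q=d(d-1)$, $0<\rho\le c(d)$ and $\nu\neq0$. If the spectra lie in $\{|\xi_1-\nu|\le\rho|\nu|\}$ and $|Q(\theta)|\ge\rho^M|Q(\tau)|$ for each $\theta$, then
$$\Big\|\sum W_\theta\Big\|_q\le C(d,M,\epsilon)K^{\epsilon}\Big(\sum\|W_\theta\|_q^2\Big)^{1/2}.$$
\end{lemma}

If $d=2$, part (a) with $r=3$ and \eqref{norms} give
$\sigma^3|Y_i|\le N^{O(a)}K^{-1-6\eta}|\Omega|$. By \eqref{first},
\begin{equation}\label{end2}
|Y|\le N^{O(a)}(\sigma K)^{-1}K^{-p\eta}|\Omega| .
\end{equation}

Let $d\ge3$. Each term of $W$ has spectrum in a slab $|\xi_1-mr_{i+1}|\le6r_{i+1}$, where $m$ is an integer and $|m|\ge e^{\kappa R}$. Write $W=\sum_mW^m$ accordingly. For an $(i+1)$-cube $Z$, the functions $\psi_ZW^m$ have boundedly overlapping spectra. Summing over $Z\subset\Omega^*_{i+1}$ and using H\"older's inequality, we obtain
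$$
\sigma^2|Y_i|\lesssim|\Omega^*_{i+1}|^{1-2/q}\sum_m\|W^m\|_q^2 .
$$
Lemma \ref{cone}(b) applies to each $W^m$, with $\rho=6e^{-\kappa R}$. Since $v(s_i)<\infty$, we may take $M$ independent of $N$. Each arc has at most $2N^a$ children, so
$$\sum_m\|W^m\|_q^2\le N^{O(a)}\sum_{\theta'}\|\widetilde F_{\theta'}\|_{2q}^4 ,$$
the last sum being over level $i+1$. Since $i$ is good, \eqref{unif} gives $|\Omega^*_{i+1}|\le N^{O(a)}|Y_i|$. Finally $|\widetilde F_{\theta'}|\lesssim\sigma$ and $2q\ge p$. Together with \eqref{norms} these facts yield
$$
\sigma^q|Y_i|\le N^{O(a)}K^{q/2-1}\sum_{\theta'}\|\widetilde F_{\theta'}\|_{2q}^{2q}
\le N^{O(a)}K^{q/2-1}\sigma^{2q-p}K^{1-p/2-p\eta}|\Omega| .
$$
Because $p-q=2d$, inequality \eqref{first} now gives
\begin{equation}\label{end3}
|Y|\le N^{O(a)}(\sigma K)^{-d}K^{-p\eta}|\Omega| .
\end{equation}

Recall that $\sigma K\gtrsim1$, $K\ge N^{\eta/40}$ and $|Y|\ge N^{-o(1)}|\Omega|$. So \eqref{end2} and \eqref{end3} are impossible when $a$ is small in terms of $d$ and $\eta$. Thus $\eta\le0$, and \eqref{l2} completes the induction.
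\end{proof}

\noindent{\bf Proof of Theorem \ref{mean}.}
\begin{proof}
B\'ar\'any, Matou\v sek and P\'or \cite{BMP} proved that a curve in $\bbR^m$ which meets every hyperplane at most $m+1$ times can be cut into $C(m)$ convex curves. (For $m=1$ this is elementary.) Apply this successively to the projections of $\gamma$ to the first $d-1,d-2,\dots,1$ coordinates. By the triangle inequality we may then assume that all these projections are convex, and that $N>d$. List the points in order as $\xi_1,\dots,\xi_N$ and put $y_j=\xi_{j+1}-\xi_j$. After changing the signs of some coordinates,
\begin{equation}\label{minors}
\det(\pi_my_j,\dots,\pi_my_{j+m-1})>0\quad\text{for all }j\text{ and all }m\le d,
\end{equation}
where $\pi_m$ is the projection to the first $m$ coordinates. Nothing else about $P$ will be used.

Fekete's lemma \cite[Chapter 2]{P} concerns a matrix with $m$ rows. It states that if all maximal minors of the first $m-1$ rows are positive, and all $m\times m$ minors with consecutive columns are positive, then all $m\times m$ minors are positive. So $\det(\pi_my_{j_1},\dots,\pi_my_{j_m})>0$ whenever $j_1<\dots<j_m$.

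Let $\varphi_l$ be the Gaussian density with mean $l+\frac12$ and a small common variance. The matrix $\big(\int_j^{j+1}\varphi_l\big)$ is close to the identity. So there are $\tilde y_l$, as close to $y_l$ as we wish, such that the curve defined by $\tilde\gamma(1)=\xi_1$ and $\tilde\gamma'=\sum\tilde y_l\varphi_l$ has $\tilde\gamma(j)=\xi_j$ for all $j$. For $l_1<\dots<l_m$ the Wronskian of $\varphi_{l_1},\dots,\varphi_{l_m}$ is a positive multiple of a Vandermonde determinant. By the Cauchy--Binet formula, $\tilde\gamma$ is admissible.

By Lemma \ref{geom}(c) and \eqref{buffer}, $\xi_j$ is interior to the set $S([j-\frac12,j+\frac12])$ of this curve. Apply the inequality just proved to $f_j(x)=a_{\xi_j}e^{2\pi ix\cdot\xi_j}\psi(x/X)$, where $\psi\ne0$ is a Schwartz function with compact spectrum, and let $X\to\infty$. This gives the first assertion, and hence the second for $2s=p$. Smaller $s$ follow from H\"older's inequality, and larger $s$ from the trivial bound $N$ for the sum.
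\end{proof}

\noindent{\bf Proof of Theorem \ref{seq}.}
\begin{proof}
The set $P$ of points $(n,\dots,n^k,a_n)$ satisfies \eqref{minors} with $d=k+1$. Indeed, for $m\le k$ the determinants are Vandermonde determinants, and for $m=k+1$ they are positive multiples of the differences of order $k+1$. The first $k$ coordinates of a sum of $s$ points of $P$ take at most $C(s)N^{k(k+1)/2}$ values. By the Cauchy--Schwarz inequality, the number of solutions is therefore at most
$$C(s)N^{k(k+1)/2}J_s(P)\le C(s,\epsilon)N^{2s-k-1+\epsilon}.$$
The bound for the number of sums follows by another use of that inequality.
\end{proof}

\section{Proofs of lemmas}

\noindent{\bf Proof of Lemma \ref{geom}.}
\begin{proof}
Write $x\cdot\gamma'=x_1+x'\cdot\Gamma$. If $x'=0$ this is constant and the assertions about $x$ are clear. Otherwise its derivative has at most $d-2$ zeros, by induction on $d$. By Rolle's theorem $x\cdot\gamma'$ has at most $d-1$ zeros.

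For (a), it follows that $x\cdot\gamma'$ is monotone on one of the $d-1$ intervals $[t_m,t_{m+1}]$. The maximum of $|x\cdot\gamma'|$ on that interval is at least $h_E(x)$, and it is attained at an endpoint. Thus $\conv(\pm\gamma'(t_m))\supset E$, and we compare volumes.

For (b), group the arcs into $2d$ consecutive triples. One triple spans an interval with no interior zero of $x\cdot\gamma'$ or $x\cdot\gamma''$. There $|x\cdot\gamma'|$ is monotone. So on the middle arc it is at least its maximum over one of the outer arcs, which is at least $h_E(x)$.

For (c), let $J$ be the containing arc. If $x\cdot\gamma'\ge0$ on $J$, then (b) gives $x\cdot\int_J\gamma'\ge rh_E(x)$. Every linear functional which is nonnegative on $\cC(J)$ is therefore nonnegative on $\int_J\gamma'+rE$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{broad}.}
\begin{proof}
Fix $\epsilon>0$. Divide $H$ into at most $2N^\epsilon$ parts $H'$ of size at most $N^{1-\epsilon}$, using either blocks or the given ordering. By \eqref{lp}, $\int\max|f_{H'}|^p\le N^{p\beta(1-\epsilon)+o(1)}$. So, after removing a set which carries a negligible part of $\int_\Omega|f|^p$, we have $\max|f_{H'}|\le N^{-\beta\epsilon/2}|f|$ on $\Omega$. Since $H$ is large, at each remaining point at least $M$ parts satisfy $|f_{H'}|\ge N^{-2\epsilon}|f|$. Fixing these parts by the pigeonhole principle loses a factor $O(N^{M\epsilon})$. Now let $\epsilon\to0$ slowly with $N$.
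\end{proof}

The next two proofs use the following observation. The {\it width} of a set along $x$ is the length of its image under $\xi\mapsto x\cdot\xi$.

\begin{lemma}\label{orth}
Fix $0<s\le1/L$ and let $H$ be large on $\Omega$. Suppose that to each block $J$ of depth $s$ which meets $H$ there correspond a vector $x_J$ and a set of indices $H_J$ such that

\noindent{\rm(i)} the blocks $\theta$ of depth $Ls$ which meet $H_J$ lie in one arc on which $x_J\cdot\gamma'\ne0$, and

\noindent{\rm(ii)} for these $\theta$, $\int_\theta|x_J\cdot\gamma'|$ is at least the width of $S(J)$ along $x_J$.

\noindent Then $\min_J|f_{H_J}|\le N^{-s}|f|$ on $\Omega$, except on a set over which the integral of $|f|^p$ is at most $N^{p\beta-s+o(1)}$.
\end{lemma}

\begin{proof}
By (i), the intervals $x_J\cdot S(\theta)=x_J\cdot\gamma(\theta)$ do not overlap. By (ii), the functions $f_{H_J\cap\theta}\,f_{H\cap J}^{(p-2)/2}$ have boundedly overlapping spectra. (Recall that $p$ is even.) Plancherel's theorem, H\"older's inequality and \eqref{blocks} give
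$$
\int|f_{H_J}|^2|f_{H\cap J}|^{p-2}\lesssim\sum_\theta\|f_{H_J\cap\theta}\|_p^2\,\|f_{H\cap J}\|_p^{p-2}\le N^{p\beta-2ps+o(1)} .
$$
At each point of $\Omega$ some $J$ has $|f_{H\cap J}|\ge N^{-s-o(1)}|f|$. At an exceptional point the integrand for that $J$ is at least $N^{-ps-o(1)}|f|^p$. Sum over the $O(N^s)$ blocks $J$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{profile}.}
\begin{proof}
Start with the set of all indices. Lemma \ref{broad} gives blocks $I_1,\dots,I_M$ which are large on a set $\Omega$, where $M=M(d)$ is large. Choose an interior point $t_m$ of each. By Lemma \ref{geom}, any $d$ of the vectors $\gamma'(t_m)$ are independent. For any such system, Forster's theorem \cite{F} provides a linear change of coordinates after which the corresponding unit vectors $z_m$ satisfy
$$\sum_m(x\cdot z_m)^2=\frac Md\,|x|^2 .$$
We use these coordinates, without changing the parameter. There is then a vector $e$ with $e\cdot\gamma'=1$.

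The spherical curve $T=\gamma'/|\gamma'|$ meets each great hypersphere at most $d-1$ times. By Crofton's formula its length is at most $\pi(d-1)$. Drop the $O(d^2)$ blocks $I_m$ on which $T$ has length more than $1/(4d)$, and assume that $I_1$ remains. If $M$ is large, then for each unit vector $x$ a remaining $m$ has $|x\cdot z_m|\ge1/(2d)$, and so
\begin{equation}\label{for}
|x\cdot T|\ge1/(4d)\quad\text{on }I_m .
\end{equation}
For an arc $\theta$ in a remaining block $I_m$ put
$$
\lambda(\theta)=\int_\theta|\gamma'|,\qquad\omega(\theta)=\min_{|x|=1}\max_\theta|x\cdot T| .
$$
Since $z_m\cdot T\ge1/2$ on $\theta$, the set $S(\theta)$ lies in a translate of $2\lambda(\theta)\conv(\pm T(\theta))$. Its width is thus at most $4\lambda(\theta)$ along every unit vector, and at most $4\lambda(\theta)\omega(\theta)$ along one.

Fix $0<s\le L^{-2}$, and suppose that $H\subset I_1$ is large on $\Omega$. We claim that there are $\delta>0$ and $H'\subset H$, large on a subset of $\Omega$, with
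\begin{equation}\label{thr}
\lambda(\theta_j(s))\,\omega(\theta_j(s))\ge\delta,\qquad\lambda(\theta_j(L^2s))\le128d\,\delta\qquad(j\in H').
\end{equation}
Order $H$ by the value of the product in \eqref{thr}. Lemma \ref{broad}, with $M=2$, gives $\delta$ and sets $H^-,H^+$, both large after shrinking $\Omega$, on which this product is respectively at most $\delta$ and at least $\delta$. For a block $J$ of depth $s$ meeting $H^-$, choose a unit $x_J$ along which $S(J)$ has width at most $4\delta$. Choose $m$ for $x_J$ by \eqref{for}, and let
$$H_J=\{j\in I_m:\lambda(\theta_j(Ls))>16d\,\delta\}.$$
Lemma \ref{orth} applies to $H^-$. Since every $I_m$ is large, we find that for some $m$ the set
$$\{j\in I_m:\lambda(\theta_j(Ls))\le16d\,\delta\}$$
is large after shrinking $\Omega$ again. Apply Lemma \ref{orth} to this set at depth $Ls$, taking every $x_J$ to be $z_1$ and every $H_J$ to be $\{j\in H^+:\lambda(\theta_j(L^2s))>128d\,\delta\}$. It shows that the rest of $H^+$ is large on a subset of $\Omega$. This proves the claim.

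Use the claim with $s=s_*/L^2$ and then with $s=s_*$. We get an essential $G\subset I_1$ and numbers $\delta_1,\delta_2$ such that, for $j\in G$,
\begin{equation}\label{thr2}
\begin{gathered}
\lambda(\theta_j(s_*/L^2))\ge\delta_1\gtrsim\lambda(\theta_j(s_*)),\\
\lambda(\theta_j(s_*))\,\omega(\theta_j(s_*))\ge\delta_2\gtrsim\lambda(\theta_j(1/4)).
\end{gathered}
\end{equation}
Let $R=\log(\delta_1/\delta_2)$, so that $\omega(\theta_j(s_*))\gtrsim e^{-R}$. The length of $T$ on $\theta$ is at least $\omega(\theta)$, and $G$ meets $N^{s_*-o(1)}$ blocks of depth $s_*$. Hence $R\to\infty$.

It remains to pass from $\lambda$ and $\omega$ to $|\theta|$ and $Q$. On $I_1$ the function $h=z_1\cdot\gamma'$ is comparable to $|\gamma'|=1/(e\cdot T)$. So $h\gtrsim1/|e|$ throughout $I_1$, while $h\lesssim e^R/|e|$ somewhere in each $\theta_j(s_*)$, $j\in G$. Unless $h$ is constant, it takes each value at most $d-1$ times. Let $\epsilon\to0$ slowly with $N$. Cut $I_1$ where $\log h$ equals one of the $O(1/\epsilon)$ multiples of $\epsilon R$ in or adjacent to the range just described. Remove from $G$ the blocks of depth $\epsilon$ which contain a cut, and pass to an essential part lying in one of the resulting intervals. Then, for some $h_0$, we have $|\gamma'|=h_0e^{o(R)}$ on $\theta_j(s)$ for all $j\in G$ and each fixed $s>0$. For these blocks
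$$
\lambda(\theta)=h_0e^{o(R)}|\theta|,\qquad
e^{-o(R)}\omega(\theta)^d\le h_0^{-d}|Q(\theta)|\le e^{o(R)} .
$$

Take $\ell_0=\delta_1/h_0$ and $v_0=h_0^d$. Fix a countable dense set of depths containing $s_*/L^2$, $s_*$ and $1/4$. As $[-\infty,\infty]$ is compact, finite partitions of $G$ and a diagonal argument give an essential subset on which the two limits in the lemma exist uniformly at these depths. Extend $\ell$ and $v$ monotonically. By monotonicity the convergence holds at every regular depth $s$, and even at depths $s+o(1)$. The asserted inequalities follow from \eqref{thr2}.
\end{proof}

\noindent{\bf Proof of Lemma \ref{two}.}
\begin{proof}
Zoom at $u$ to a block $\tau$. The old depth $s$ becomes $b=(s-u)/(1-u)<1/2$. The symbols $\ell(s)$, $\ell(t)$, $v(s)$, $v(u)$ keep their old meanings.

For (a), Lemma \ref{broad} gives blocks $I_1,\dots,I_{6d}$ of depth $o(1)$ with each $G\cap I_m$ large on a set $\Omega$. Since $u$ is regular, \eqref{vol} gives $Q(I_m)\supset e^{-o(R)}Q(\tau)$. For a block $J$ of depth $b$ meeting $G$, comparison of volumes gives an $x_J$ with
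$$
h_{Q(\tau)}(x_J)=1,\qquad h_{Q(J)}(x_J)\le\big(|Q(J)|/|Q(\tau)|\big)^{1/d}.
$$
The width of $S(J)$ along $x_J$ is at most $2|J|h_{Q(J)}(x_J)$. By Lemma \ref{geom}(b), $|x_J\cdot\gamma'|\ge e^{-o(R)}$ throughout some $I_m$. Put $H_J=G\cap I_m$. A block of depth $Lb$ meeting $H_J$ contains a block of old depth $t$ meeting $G$. So if (a) fails, condition (ii) of Lemma \ref{orth} holds for large $N$, with $H=G$ and with $b$ in place of $s$. The conclusion of that lemma contradicts the largeness of the sets $G\cap I_m$.

Suppose next that (b) fails. By \eqref{vol} and Lemma \ref{geom}(c) there is a $\delta$ with two properties. Each block $\theta$ of depth $b+b/L$ meeting $G$ has length at most $\delta$, and any arc containing $6d$ blocks of depth $b$ meeting $G$ absorbs $E=\delta Q(\tau)$. Number these blocks of depth $b$, and discard the first and last $6d$. Classify the remaining $\theta$ by their position in their block of depth $b$ and by the number of that block modulo $12d+1$. There are $O(N^{b/L})$ classes. By \eqref{buffer}, the sets $S(\theta)+E$ in one class lie in the sets $S$ of at most $2N^b$ disjoint arcs.

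Fix a class and write $f_\theta=f_{G\cap\theta}$. Choose coordinates in which $E$ is comparable to the unit ball, and a Schwartz function $\psi$ with spectrum in $E$. Apply \eqref{l2} to the functions $f_\theta\,\psi(\cdot-z)$. Each has spectrum in a translate of $2E$, so its $L^p$ norm is controlled by its $L^2$ norm. Taking the $L^p$ norm in $z$ gives
\begin{equation}\label{sq}
\Big\|\sum f_\theta\Big\|_p^2\le N^{2\eta b+o(1)}\Big\|\sum|f_\theta|^2\Big\|_{p/2}.
\end{equation}
Write $|f_\theta|^2=\sum_{j\in G\cap\theta}|f_j|^2+W_\theta$. The diagonal terms contribute at most $\sum\|f_j\|_p^2\le N^{2\beta-2\eta}$ to the last norm. By \eqref{basic}, $W_\theta$ has spectrum in $\pm\cC(\theta)$. By \eqref{lp} and H\"older's inequality,
$$\sum\|W_\theta\|_{p/2}^{p/2}\le N^{p\beta(1-b)+o(1)}.$$
Thus Lemma \ref{cone}(a) gives
$$
\Big\|\sum W_\theta\Big\|_{p/2}\le N^{b(1-4/p)+2\beta(1-b)+o(1)}=N^{2\beta-2\eta b-2b/p+o(1)} .
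$$
Inserting these bounds in \eqref{sq}, summing over the classes, and restoring the discarded blocks, we obtain
$$
\|f\|_p\le N^{\beta+o(1)}\big(N^{b/L-\eta(1-b)}+N^{b/L-b/p}+N^{-\beta b}\big).
$$
Since $1/L=\eta/p$, $\eta\le1/2$ and $b<1/2$, the three exponents in parentheses are negative. But $G$ is essential.
\end{proof}

\noindent{\bf Proof of Lemma \ref{prune}.}
\begin{proof}
We may assume that $F\ne0$ and that $E$ is comparable to the unit ball. The first assertion follows by writing $F$ as its convolution with a modulated Schwartz function. Choose a Schwartz function $\psi\ge0$ with spectrum in $E$ and $\sum_{z\in\mathbb Z^d}\psi(x-z)=1$. Put $\mu_z=(|F|^2*w(z))^{1/2}$, and let $\chi_\lambda$ be the sum of the $\psi(\cdot-z)$ with $\lambda\le\mu_z<2\lambda$. We have
$$
|F(x)|\lesssim\mu_z(1+|x-z|)^{A/2},\qquad\mu_z^2\lesssim(1+|x-z|)^A\,|F|^2*w(x).
$$
The two bounds follow from the rapid decay of $\psi$.
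\end{proof}

\noindent{\bf Proof of Lemma \ref{cone}.}
\begin{proof}
For (a) we argue as in \cite{CDW}. Since $\Gamma_1$ is strictly monotone, the double sectors $\{\xi_2/\xi_1\in\Gamma_1(\theta)\}$ do not overlap. Let $P_\theta$ be the corresponding Fourier projections. They are uniformly bounded on $L^t$, $1<t<\infty$, by the boundedness of the Hilbert transform. The map $(W_\theta)\mapsto\sum P_\theta W_\theta$ has norm at most $1$ from $\ell^2(L^2)$ to $L^2$, and at most $C(t)K$ from $\ell^t(L^t)$ to $L^t$. Interpolate, with $t$ large.

For (b) we adapt the iteration of \cite{PS}, using volume to count the steps. For an arc $J$ put
$$\Delta(J)=\conv\Gamma(J)-\conv\Gamma(J).$$
The central section $\{\xi_1=0\}$ of $Q(J)$ is $\Delta(J)/2$, so $|\Delta(J)|$ and $|Q(J)|$ are comparable. By a {\it run} we mean a set of consecutive arcs $\theta$, or the arc which they span. Write $W_J$ for the sum of the $W_\theta$ in a run $J$.

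Given a run $J$, divide it from left to right into minimal runs $J'$ with $\Delta(J')\supset\rho\Delta(J)$, possibly leaving a last run without this property. Fix $\zeta\in\Gamma(J)$. The linear map
$$(\xi_1,\xi')\mapsto(\xi'-\xi_1\zeta)/\nu$$
sends the spectrum of $W_{J'}$ into $\conv\Gamma(J')-\zeta+\rho\Delta(J)$. For the curve $\Gamma$, each complete $J'$ absorbs $\rho\Delta(J)$. So, with at most three exceptions, \eqref{buffer} places $\conv\Gamma(J')+\rho\Delta(J)$ in the set $S$, for $\Gamma$, of the arc spanned by $J'$ and its two neighbors. Separate the $J'$ into three classes according to their position modulo $3$. A linear change of variables, Fubini's theorem and the induction hypothesis give
$$
\|W_J\|_q\le C(d,\epsilon)K^\epsilon\Big(\sum_{J'}\|W_{J'}\|_q^2\Big)^{1/2}.
$$

At the cost of a factor $\sqrt2$, detach the last $\theta$ from each complete $J'$. Each resulting run $J''$ is either a single $\theta$ or has $\Delta(J'')\not\supset\rho\Delta(J)$. In the second case \eqref{vol} gives $|\Delta(J'')|\le\rho^{1/2}|\Delta(J)|$, since $\rho\le c(d)$. Repeat the construction on these runs. By the lower bound for $|Q(\theta)|$, only single arcs remain after $C(d,M)$ steps. As $\epsilon$ is arbitrary, (b) follows.
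\end{proof}

\begin{thebibliography}{GLYZ}

\bibitem[BMP]{BMP} I. B\'ar\'any, J. Matou\v sek and A. P\'or, {\it Curves in $\bbR^d$ intersecting every hyperplane at most $d+1$ times}, J. Eur. Math. Soc. {\bf 18} (2016), 2469--2482.

\bibitem[BDG]{BDG} J. Bourgain, C. Demeter and L. Guth, {\it Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. {\bf 184} (2016), 633--682.

\bibitem[BG]{BG} J. Bourgain and L. Guth, {\it Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. {\bf 21} (2011), 1239--1295.

\bibitem[BHR]{BHR} P. J. Bradshaw, B. Hanson and M. Rudnev, {\it Higher convexity and iterated second moment estimates}, arXiv:2104.11330.

\bibitem[CDW]{CDW} A. Cushman, C. Demeter and S. Wu, {\it Near optimal three-fold additive energy bound for points on convex curves}, arXiv:2608.12316.

\bibitem[F]{F} J. Forster, {\it A linear lower bound on the unbounded error probabilistic communication complexity}, J. Comput. System Sci. {\bf 65} (2002), 612--625.

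\bibitem[GLYZ]{GLYZ} S. Guo, Z. K. Li, P.-L. Yung and P. Zorin-Kranich, {\it A short proof of $\ell^2$ decoupling for the moment curve}, Amer. J. Math. {\bf 143} (2021).

\bibitem[GM]{GM} L. Guth and D. Maldague, {\it Small cap decoupling for the moment curve in $\bbR^3$}, Anal. PDE {\bf 17} (2024).

\bibitem[GMW]{GMW} L. Guth, D. Maldague and H. Wang, {\it Improved decoupling for the parabola}, J. Eur. Math. Soc. {\bf 26} (2024).

\bibitem[HRR]{HRR} B. Hanson, O. Roche-Newton and M. Rudnev, {\it Higher convexity and iterated sum sets}, arXiv:2005.00125.

\bibitem[O]{O} D. M. Oberlin, {\it Convolution with measures on flat curves in low dimensions}, arXiv preprint, November 2009.

\bibitem[P]{P} A. Pinkus, {\it Totally Positive Matrices}, Cambridge University Press, 2010.

\bibitem[PS]{PS} M. Pramanik and A. Seeger, {\it $L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. {\bf 129} (2007), 61--103.

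\bibitem[R]{R} H. Roy, {\it Uniform decoupling for convex curves}, arXiv:2505.02981.

\bibitem[W]{W} T. D. Wooley, {\it Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. {\bf 118} (2019), 942--1016.

\end{thebibliography}

\end{document}
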